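\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks = true}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}

\renewcommand{\phi}{\varphi}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\hCH}{\widehat{\mathrm{CH}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}

\title{The $\phi$-invariants of Sections and the Relative Bogomolov Conjecture}
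\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

In 2010, Shou-Wu Zhang \cite{Zha10} showed that the Hodge index conjecture of Gillet--Soul\'e bounds the admissible volume of a curve from below by its $\phi$-invariants, and so leads to an effective Bogomolov conjecture. Weaker but unconditional bounds were found later, see \cite{dJo18,Wil}. Yuan \cite{Yua} put such bounds in families and obtained a uniform Bogomolov theorem, and Song \cite{Son} described the resulting adelic divisor near the boundary of the moduli space. The uniform theorem is one consequence of a much broader statement, the relative Bogomolov conjecture, which is still open.

Here we carry Zhang's strategy over to the relative conjecture. There are two parts.

(1) Define a $\phi$-invariant for a section of an abelian scheme over a curve. Show that it is positive outside one explicit case, and that the Gillet--Soul\'e conjecture makes it a lower bound for the height of the section.

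(2) Deduce that the Gillet--Soul\'e conjecture implies the relative Bogomolov conjecture, for all abelian schemes and for subvarieties of every dimension.

The two main results are conditional. They use a single consequence of the Gillet--Soul\'e conjecture, the inequality (H) of \S\ref{GSconj} for cycles of codimension two. We have not been able to remove this hypothesis. The unconditional bounds for curves use the diagonal, which is a divisor in the fiber square of the curve. The fiber square of a section is the section itself, and we know no substitute.

\subsection{The $\phi$-invariants of Sections}

Let $C$ be a smooth affine curve over a number field $K$. Let $A\to C$ be an abelian scheme of relative dimension $g\geqslant2$, with a symmetric, rigidified and relatively ample line bundle $\Theta$. A section $s$ gives a nef adelic line bundle $\bar L=s^*\bar\Theta$ on $C$ in the sense of Yuan--Zhang \cite{YZ}. Its height function is the N\'eron--Tate height $\hat h(s(t))$. Assume that $\deg L>0$.

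The derivative of the Betti coordinates of $s$ spans a complex line in $\Lie(A_t)$ wherever it is nonzero. Let $\Pi(t)$ be the orthogonal projector onto this line. The invariant $\phi(s)\geqslant0$, defined in \S\ref{DefPhi}, measures how far $\Pi$ is from being an endomorphism of $A$. Like the Zhang--Kawazumi invariant, it is given by archimedean integrals.

\begin{theorem}\label{Positive}
If $\phi(s)=0$, then over $\bar K$ a nonzero multiple of $s$ is the sum of a section of an elliptic subscheme and a constant section of a constant abelian subscheme.
\end{theorem}

\begin{theorem}\label{Inequality}
Assume (H). There is a constant $c(g)>0$, depending only on $g$, such that
\begin{align*}
\frac{\bar L^2}{\deg L}\geqslant c(g)\,\phi(s).
\end{align*}
\end{theorem}

Suppose that the generic fiber is geometrically simple and not isotrivial, and that $s$ is not torsion. Under (H), the two theorems show that $\hat h(s(t))\geqslant c(g)\phi(s)/3>0$ for all but finitely many $t\in C(\bar K)$. Such a gap was conjectured by Zhang in \cite[\S4]{Zha98}.

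Theorem \ref{Positive} is proved in \S\ref{DefPhi}, and Theorem \ref{Inequality} in \S\ref{Proof2}. The role of the Gross--Schoen cycle is played by an explicit quadratic polynomial $\bar Z$ in invariant line bundles on $A$. If the height of $s$ is small, then $\bar Z$ is almost primitive and has almost zero square, while its curvature form records $\Pi$.

\subsection{The Relative Bogomolov Conjecture}

The conclusion of the next theorem is the relative Bogomolov conjecture, as formulated by Dimitrov--Gao--Habegger \cite[Conj.~1.2]{DGH}.

\begin{theorem}\label{RBC}
Assume (H). Let $A\to S$ be an abelian scheme of relative dimension $g$ over a smooth quasi-projective variety over $\bar\Q$. Let $\hat h$ be the fiberwise N\'eron--Tate height of a symmetric relatively ample line bundle. Let $X\subset A$ be an irreducible subvariety dominating $S$, whose geometric generic fiber is irreducible and lies in no proper algebraic subgroup. If $\dim X<g$, then for some $\varepsilon>0$ the set
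$$\{x\in X(\bar\Q):\hat h(x)\leqslant\varepsilon\}$$
is not Zariski dense in $X$.
\end{theorem}

When $S$ is a point, the conclusion is the theorem of Ullmo and Zhang, and the isotrivial case follows from it \cite{DGH}. DeMarco--Mavraki \cite{DM} proved it for sections of fiber products of elliptic surfaces, and K\"uhne \cite{Kuh} for fiber products of elliptic families in general. The version for torsion points is a theorem of Gao--Habegger \cite{GH}.

The proof is in \S\ref{Proof3}. Gao's theorem on the Betti rank \cite{Gao} reduces the problem to a non-degenerate section. If its height is zero, we cut the base by small sections. This gives curves whose heights tend to zero and whose $\phi$-invariants do not. That contradicts Theorem \ref{Inequality}, because $c(g)$ does not depend on the curve.

\section{Adelic Line Bundles on Abelian Schemes}

\subsection{Preliminaries on Adelic Line Bundles}

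We follow \cite{YZ}. Line bundles have rational coefficients and are written additively. A variety $X$ over a number field is viewed as a scheme over $\Q$, so that $X(\C)$ and all intersection numbers include all complex embeddings. Functions on $X(\C)$ are real and invariant under complex conjugation.

In this paper \emph{nef} means strongly nef, that is, a limit of nef hermitian line bundles on projective models. An integrable line bundle is a difference of nef ones, and intersection numbers are the limits of those of the nef approximations. Products with bars are arithmetic intersection numbers, and products without bars are geometric ones.

Let $a(f)$ be the trivial bundle with $\|1\|=e^{-f}$. Its curvature is $dd^cf$, where $dd^c=\frac{i}{\pi}\partial\bar\partial$. If $\dim X=d$ and the $\bar M_i$ are integrable, then
\begin{align}\label{Integration}
a(1)\bar M_1\cdots\bar M_d=M_1\cdots M_d=\int_{X(\C)}c_1(\bar M_1)\wedge\cdots\wedge c_1(\bar M_d).
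\end{align}
The second equality is the integration formula of \cite{Guo}. If $\bar M$ is nef and $M^d>0$, the fundamental inequality \cite[\S5.3]{YZ} says that the essential minimum of $\bar M$ is at least $\bar M^{d+1}/((d+1)M^d)$.

\begin{lemma}\label{Glue}
Let $\bar M$ be nef, with a smooth metric of positive curvature on an open set $G\subset X(\C)$, and let $F\subset G$ be compact. Then $\bar M$ is a limit of nef hermitian line bundles whose curvature equals $c_1(\bar M)$ near $F$.

In particular, $\bar M+a(1\pm f)$ is nef if $f$ is smooth and supported in $F$, $|f|\leqslant1$, and $\pm dd^cf\leqslant c_1(\bar M)$.
\end{lemma}

\begin{proof}
On $X(\C)$, write the metrics of a nef approximation as those of $\bar M+a(u_k)$, where $u_k\to0$ locally uniformly. Choose a smooth function $\theta$ with compact support in $G$ which equals $1$ near $F$. Choose $\delta_k\to0$ with $|u_k|<\delta_k/2$ near the support of $\theta$. There, replace $u_k$ by $\max\{u_k,\delta_k(\theta-1/2)\}$. This function equals $u_k$ outside the support of $\theta$ and is constant near $F$. For large $k$ the new metric is semipositive. Heights have only increased, so it is nef.
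\end{proof}

\subsection{Invariant Line Bundles and Betti Forms}\label{Invariant}

Let $S$ be smooth, affine and geometrically integral over a number field. Let $\pi:A\to S$ be an abelian scheme of relative dimension $g\geqslant2$, with $\Theta$ and a section $s$ as in the introduction. The polarization gives a hermitian metric on each $\Lie(A_t)$.

Let $E\subset\End(A/S)_\Q$ be the space of endomorphisms fixed by the Rosati involution. They act on $\Lie(A_t)$ by hermitian operators, with eigenvalues independent of $t\in S(\C)$. The form $\tr(\gamma\gamma')$ is rational and positive definite on $E$.

Each $\gamma\in E$ corresponds to a symmetric rigidified line bundle $\Theta_\gamma$, with $\Theta_1=\Theta$. By \cite[\S6.1]{YZ}, a rigidified bundle $M$ with $[2]^*M=qM$, $q>1$, has a unique adelic extension with the same property, and the same holds for geometric adelic bundles. Since $S$ is affine, $\bar\Theta_\gamma$ is nef when $\gamma$ is positive definite. Put $\bar L_\gamma=s^*\bar\Theta_\gamma$ and $\bar L=\bar L_1$. We use the same symbols for their pull-backs to $A$.

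By uniqueness, every linear relation between pull-backs of $\Theta$ by homomorphisms $A^r\to A$ also holds for $\bar\Theta$. Hence there is an integrable bundle $\bar P$ on $A$ with
\begin{align}\label{Translate}
t_{\pm s}^*\bar\Theta=\bar\Theta\pm2\bar P+\bar L,\qquad [2]^*\bar P=2\bar P,\qquad [-1]^*\bar P=-\bar P,\qquad s^*\bar P=\bar L.
\end{align}

Over a simply connected open set of $S(\C)$, the Betti coordinates identify all fibers with one real torus. Their level sets are complex submanifolds. Projection along them gives a complex linear map $\zeta:T_xA\to\Lie(A_{\pi(x)})$. Put $\nabla s=s^*\zeta$. We say that $s$ is \emph{non-degenerate} at $t$ if $\nabla s$ is injective at $t$.

For a field $\gamma$ of hermitian operators on the Lie algebras, let $\omega_\gamma$ be the $(1,1)$-form of the hermitian form $\langle\gamma\zeta,\zeta\rangle$, and let $\omega=\omega_1$. For $\gamma\in E$, the curvature of $\bar\Theta_\gamma$ is the Betti form $\omega_\gamma$. Thus $c_1(\bar L_\gamma)$ and $c_1(\bar P)$ correspond to $\langle\gamma\nabla s,\nabla s\rangle$ and $\mathrm{Re}\langle\zeta,\nabla s\rangle$. In particular, $c_1(\bar\Theta+\bar L)$ is positive over the non-degenerate locus. Diagonalizing $\gamma$ gives
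\begin{align}\label{Trace}
\omega_\gamma\wedge\omega_{\gamma'}\wedge\omega^{g-2}=\frac{\tr\gamma\,\tr\gamma'-\tr(\gamma\gamma')}{g(g-1)}\,\omega^g.
\end{align}

Fix a complex embedding. The section $s$ has a class $[s]\in H^1(S^{\mathrm{an}},R_1\pi_*\Q)$, which is represented over $\R$ by the closed form $\nabla s$. We use the following form of Manin's kernel theorem. It follows from the theorem of the fixed part for the $1$-motive defined by $s$, see \cite{And}.

\begin{prop}\label{Manin}
If $[s]=0$, then a nonzero multiple of $s$ is a constant section of a constant abelian subscheme.
\end{prop}

\subsubsection*{Test Functions}

A \emph{test function} is a smooth function $f$ on $A(\C)$, compactly supported over the non-degenerate locus, such that
$$|f|\leqslant1,\qquad \pm dd^cf\leqslant c_1(\bar\Theta+\bar L).$$
The restriction of $df\wedge d^cf$ to the fibers is $\omega_{F_f}$ for a field $F_f$ of semipositive operators.

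We need only one kind of test function. Let $U$ be a small simply connected open subset of the non-degenerate locus, disjoint from its complex conjugate. A nonzero class $m\in H^1(A_t,\Z)$ defines a character $m:\pi^{-1}(U)\to\R/\Z$ of the Betti coordinates. Let $\chi$ be smooth with compact support in $U$. For small $\kappa>0$,
\begin{align}\label{Test}
f=\kappa\,(\chi\circ\pi)\cos(2\pi m)
\end{align}
is a test function, after extending $f$ and $\chi$ by complex conjugation. The average of $F_f$ over $A_t$ is $\kappa^2\chi(t)^2F_m(t)$. Here $\langle F_m(t)u,u\rangle$ is a fixed positive multiple of $|m^{1,0}(u)|^2$, and $m^{1,0}$ is the complex linear part of the real linear form $m$ on $\Lie(A_t)$. The multiples of the forms $m^{1,0}$ are dense in the dual of $\Lie(A_t)$.

\subsection{Definition and Positivity of the $\phi$-invariants}\label{DefPhi}

Now let $S=C$ be a curve with $\deg L>0$. Consider the probability measures
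$$\mu=\frac{c_1(\bar L)}{\deg L}\ \text{ on }C(\C),\qquad \nu=\frac{\omega^g\wedge c_1(\bar L)}{\Theta^gL}\ \text{ on }A(\C).$$
Thus $\nu$ is the Haar measure of the fibers integrated against $\mu$. On the non-degenerate locus, which has full measure, let $\Pi(t)$ be the orthogonal projector onto the image of $\nabla s$. Define $\beta\in E_\R$ by
\begin{align}\label{Beta}
\tr(\beta\gamma)=\frac{\deg L_\gamma}{\deg L}=\int\tr(\Pi\gamma)\,d\mu\qquad\text{for all }\gamma\in E.
\end{align}
Taking $\gamma=1$ gives $\tr\beta=1$. The identity extends to $\gamma\in E_\R$, and the spectral projectors of $\beta$ then give $\beta\geqslant0$. Hence $0\leqslant\beta\leqslant1$.

\begin{definition}
The $\phi$-invariant of $s$ is
$$\phi(s)=\sup_f I(f)^2,\qquad I(f)=\int_{A(\C)}\tr\big((\beta-\Pi)F_f\big)\,d\nu,$$
where $f$ runs over all test functions.
\end{definition}

Integration by parts on the fibers gives $|I(f)|\leqslant\int\tr F_f\,d\nu\leqslant g$. Hence $\phi(s)\leqslant g^2$.

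Let $\bar C$ be the smooth compactification of $C$, and let $Y\to\bar C$ be a smooth projective compactification of $A\to C$.

\begin{lemma}\label{Flat}
The geometric parts $P$ and $L$ are $\Q$-line bundles on $Y$ which are numerically trivial on every fiber of $Y\to\bar C$. Moreover $\beta\in E$.
\end{lemma}

\begin{proof}
Fix an ample class $G$ on $Y$. On the generic fiber $P$ is numerically trivial. By Zariski's lemma, the underlying bundle of $P$ has an extension $P'$ to $Y$ with $P'G^{g-1}V=0$ for every component $V$ of a fiber. The Hodge index theorem on $V$ gives $P'^2G^{g-2}V\leqslant0$, with equality only if $P'|_V$ is numerically trivial. The sum of these numbers over a fiber, with multiplicities, is zero. So $P'$ is numerically trivial on all fibers.

After adding multiples of fibers, we may assume that the rigidification extends to $P'$. On a model where $[2]$ is defined, $[2]^*P'-2P'$ is a vertical divisor which is numerically trivial on the fibers and trivial along the zero section. It is zero by Zariski's lemma. By uniqueness, $P'=P$.

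It follows that $L=s^*P$ is a $\Q$-line bundle on $\bar C$. The same argument for $\Theta_\gamma$ shows that $\deg L_\gamma\in\Q$ for all $\gamma\in E$. Hence $\beta\in E$.
\end{proof}

Now we prove Theorem \ref{Positive}.

\begin{proof}
Suppose that $\Pi(t)\neq\beta$ on some open set. By density, there is a class $m$ such that $\tr((\beta-\Pi)F_m)$ is nonzero and of constant sign on a smaller open set $U$. The function (\ref{Test}) then has $I(f)\neq0$.

So $\phi(s)=0$ forces $\Pi=\beta$. Then $\beta$ is a rational idempotent of rank one, and $(1-\beta)\nabla s=0$. A multiple of $\beta s$ lies in an elliptic subscheme, and a multiple of $(1-\beta)s$ is constant by Proposition \ref{Manin}.
\end{proof}

\section{The Hodge Index Conjecture in Codimension Two}

\subsection{The Conjecture of Gillet--Soul\'e}\label{GSconj}

Let $\cX$ be a regular integral scheme, projective and flat over $\Z$, of absolute dimension $n$. Let $\bar\cH$ be an arithmetically ample hermitian line bundle \cite{Zha95} with a smooth positive metric. We state the conjecture of \cite{GS} in its form for arithmetically ample bundles, see \cite[\S5.3]{Sou} and \cite{Mor}.

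\begin{conjecture}\label{GS}
For $2p\leqslant n$, the following hold.

(1) Multiplication by $\bar\cH^{n-2p}$ is an isomorphism $\hCH{}^p(\cX)_\R\to\hCH{}^{n-p}(\cX)_\R$.

(2) If $x\in\hCH{}^p(\cX)_\R$ is nonzero and $x\bar\cH^{n-2p+1}=0$, then $(-1)^px^2\bar\cH^{n-2p}>0$.
\end{conjecture}

For divisors, the index theorem of Moriwaki \cite{Mor} and Yuan--Zhang \cite{YZ17} is available. It shows that if $\Omega$ is a product of $n-2$ nef classes, then the form $\bar D^2\Omega$ has at most one positive direction. Hence
\begin{align}\label{HI}
(\bar D^2\Omega)(\bar\cH^2\Omega)\leqslant(\bar D\bar\cH\Omega)^2.
\end{align}
So we obtain a seminorm on $\hCH{}^1(\cX)_\R$ from
$$\|\bar D\|^2=\frac{2(\bar D\bar\cH^{n-1})^2}{\bar\cH^n}-\bar D^2\bar\cH^{n-2},$$
and it satisfies $|\bar D^2\bar\cH^{n-2}|\leqslant\|\bar D\|^2$. For $\alpha\in\hCH{}^2(\cX)_\R$, let $\|\alpha\|_*\in[0,\infty]$ be the least constant such that $|\alpha\bar D\bar\cH^{n-3}|\leqslant\|\alpha\|_*\|\bar D\|$ for all $\bar D$. Our hypothesis is the following.

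\medskip
\noindent\textbf{(H)}\quad\emph{For all $(\cX,\bar\cH)$ as above with $n\geqslant4$, and every homogeneous quadratic polynomial $\alpha$ in hermitian line bundles on $\cX$,}
$$\alpha^2\bar\cH^{n-4}\geqslant-\|\alpha\|_*^2.$$

\begin{lemma}
Part (1) of Conjecture \ref{GS} for $p=1$ and part (2) for $p=2$ imply (H).
\end{lemma}

\begin{proof}
By (1), we can write $\alpha=x+\bar\cH\bar D$ with $x\bar\cH^{n-3}=0$. By (2),
$$\alpha^2\bar\cH^{n-4}=x^2\bar\cH^{n-4}+\bar D^2\bar\cH^{n-2}\geqslant-\|\bar D\|^2.$$
The reflection $\bar D'=2(\bar D\bar\cH^{n-1}/\bar\cH^n)\bar\cH-\bar D$ satisfies $\|\bar D'\|=\|\bar D\|$ and $\alpha\bar D'\bar\cH^{n-3}=\|\bar D\|^2$. Hence $\|\bar D\|\leqslant\|\alpha\|_*$.
\end{proof}

For algebras with the K\"ahler package, this inequality and a version of the next lemma appear in the work of Zeng \cite[\S\S2--3]{Zen}.

\subsection{An Estimate for Mixed Intersection Numbers}

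We say that $\bar M$ is \emph{bounded by} $\bar\cH$ if $\bar\cH\pm\bar M$ are both nef. A product of $n$ such classes has absolute value at most $\bar\cH^n$. In particular, $\|\bar M\|^2\leqslant3\bar\cH^n$.

\begin{lemma}\label{Mixed}
If $\bar M_1,\ldots,\bar M_{n-2}$ are bounded by $\bar\cH$, then for all $\bar D,\bar D'$,
$$|\bar D\bar D'\bar M_1\cdots\bar M_{n-2}|\leqslant c_n\|\bar D\|\|\bar D'\|,$$
where $c_n$ depends only on $n$. The same holds for geometric intersection numbers on a polarized projective variety of dimension $n$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the set of classes $\bar N$ such that $\bar N-\frac13\bar\cH$ and $\frac23\bar\cH-\bar N$ are nef. It is stable under $\bar N\mapsto\bar\cH-\bar N$. We have $\bar M_i=3(\bar N_i^+-\bar N_i^-)$ with $\bar N_i^\pm=\frac12\bar\cH\pm\frac16\bar M_i\in\mathcal N$. A bound for a quadratic form gives the same bound for its bilinear form. So it suffices to find constants $b_j$ with
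$$|\bar D^2\Omega|\leqslant b_j\|\bar D\|^2\qquad\text{for }\Omega=\bar N_1\cdots\bar N_j\bar\cH^{n-2-j},\quad\bar N_i\in\mathcal N.$$

We may take $b_0=1$. For $j\geqslant1$, write $\Omega=\bar N_j\Omega'$. By induction,
$$|\bar D\bar\cH\Omega|=|\bar D\bar N_j\cdot\bar\cH\Omega'|\leqslant b_{j-1}\|\bar D\|(3\bar\cH^n)^{1/2}.$$
Since $\bar\cH^2\Omega\geqslant3^{-j}\bar\cH^n$, inequality (\ref{HI}) gives $\bar D^2\Omega\leqslant3^{j+1}b_{j-1}^2\|\bar D\|^2$. The same upper bound holds for $\bar D^2(\bar\cH-\bar N_j)\Omega'$. The sum of these two numbers is at least $-b_{j-1}\|\bar D\|^2$, which gives the lower bound. The geometric case is identical.
\end{proof}

\section{Proof of Theorem \ref{Inequality}}\label{Proof2}

We keep the notation of \S\ref{DefPhi}. Put $n=g+2$ and $e=\bar L^2/\deg L$. Since $\phi(s)\leqslant g^2$, we may assume that $e<1$. Fix $\varepsilon$ with $e<\varepsilon<1$, and fix a test function $f$. We will prove that $|I(f)|\ll\sqrt\varepsilon$. Throughout this section, implied constants depend only on $g$, and all intersection numbers on $A$ are divided by $\Theta^gL$.

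\subsection{A Cycle of Codimension Two}

Define
$$\bar H_0=2(\bar\Theta+\bar L),\qquad\bar H=\bar H_0+a(1),\qquad\bar Z=2\bar P^2+\bar\Theta_\beta\bar L.$$
By (\ref{Translate}) and $0\leqslant\beta\leqslant1$, the seven classes
\begin{align}\label{Seven}
\bar H_0,\qquad\bar H_0\pm\bar P,\qquad\bar H_0\pm\bar L,\qquad\bar H_0\pm\bar\Theta_\beta
\end{align}
are nef.

\begin{lemma}\label{Cycle}
(1) $H_0^{g+1}=2^{g+1}(g+1)$ and $\bar H_0^n\ll e$.

(2) $|\bar Z^2\bar H^{n-4}|\ll e$.

(3) $\bar Z\,a(f)^2\bar H^{n-4}=\dfrac{2^{g-2}}{g(g-1)}\,I(f)$.

(4) $ZH_0^{g-2}D=0$ for every divisor $D$ on a smooth projective model dominating $Y$.
\end{lemma}

\begin{proof}
The map $[2]$ has degree $4^g$. It multiplies $\bar\Theta$ by $4$ and fixes $\bar L$. So a top-degree monomial in these two classes vanishes unless $\bar\Theta$ occurs exactly $g$ times. This holds both geometrically and arithmetically. By the projection formula, $\bar\Theta^g\bar L^2=e$ in our normalization. This proves (1).

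Next we compute the curvature of $\bar Z$. Choose a unitary basis of $\Lie(A_t)$ in which $\nabla s=(\tau,0,\ldots,0)$. Scale the coordinates so that $\omega=i\sum_j\zeta_j\wedge\bar\zeta_j$. Then
$$c_1(\bar L)=i\tau\wedge\bar\tau,\qquad c_1(\bar P)=\tfrac i2(\zeta_1\wedge\bar\tau+\tau\wedge\bar\zeta_1).$$
Thus $2c_1(\bar P)^2=-\omega_\Pi\wedge c_1(\bar L)$, and the curvature of $\bar Z$ is the closed form
$$z=\omega_{\beta-\Pi}\wedge c_1(\bar L).$$

Since $z\wedge z=0$, formula (\ref{Integration}) gives $\bar Z^2\bar H^{n-4}=\bar Z^2\bar H_0^{n-4}$. All factors on the right are bounded by $\bar H_0$, so (2) follows from (1).

By Stokes' theorem, the left side of (3) is
$$-\frac{2^{g-2}}{\Theta^gL}\int df\wedge d^cf\wedge z\wedge\omega^{g-2}.$$
Since $z$ contains the factor $c_1(\bar L)$, only the restriction of $df\wedge d^cf$ to the fibers matters. Now (3) follows from (\ref{Trace}) and $\tr(\beta-\Pi)=0$.

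For (4), note that each term of $Z$ has a factor $P$ or $L$. By Lemma \ref{Flat}, the number $ZH_0^{g-2}D$ depends only on the restriction of $D$ to the generic fiber. It is also invariant under $D\mapsto[-1]^*D$. So we may assume that this restriction is symmetric, and then replace $D$ by $\Theta_\gamma$ for some $\gamma\in E$. By (\ref{Integration}) and (\ref{Trace}), the number is a multiple of $\int\tr((\beta-\Pi)\gamma)\,d\mu$. This is zero by (\ref{Beta}).
\end{proof}

\subsection{Passing to Regular Models}

Hypothesis (H) concerns regular projective models, so we approximate. Choose nef approximations of the seven classes (\ref{Seven}). We take the $k$-th terms on a common model, whose generic fiber is smooth and dominates $Y$. By Lemma \ref{Glue}, we may assume that the approximations of $\bar H_0$ have curvature $c_1(\bar H_0)$ near the support of $f$.

Pull everything back to a regular projective alteration $\cX_k$ of this model \cite{dJ96}. We divide intersection numbers on $\cX_k$ also by the degree of the alteration. Both (H) and Lemma \ref{Mixed} are unaffected by such a normalization.

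Add a small positive multiple $\bar\cG$ of an arithmetically ample bundle to each of the seven approximations. By Richberg's theorem, we can make their metrics smooth and positive by an arbitrarily small uniform change. We leave the approximation of $\bar H_0$ unchanged near the preimage of the support of $f$, where it is already smooth.

Let $\bar\cH_0$ be the average of the seven resulting bundles. Let $\bar\cP,\bar\cL,\bar\cT$ be half the differences of the three pairs, and put
$$\bar\cH=\bar\cH_0+a(1),\qquad\bar\cZ=2\bar\cP^2+\bar\cT\bar\cL.$$
We omit the index $k$, and $o(1)$ refers to $k\to\infty$. Take the perturbations on each $\cX_k$ small enough. Then the following hold.

(a) The classes $\bar\cP,\bar\cL,\bar\cT$ are bounded by $7\bar\cH_0$, and $a(f)$ is bounded by $7\bar\cH$.

(b) The intersection numbers of $\bar\cH_0,\bar\cP,\bar\cL,\bar\cT,\bar\cG$ converge to those of $\bar H_0,\bar P,\bar L,\bar\Theta_\beta,0$. This includes products with $a(1)$ and $a(f)$, and geometric products with $P$ and $L$.

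(c) The geometric class $\cH'=\cH-\cG$ is nef. The classes $\cH',\cP,\cL,\cT$ are pulled back from the model before alteration.

In particular $\bar\cH^n\ll1$ and $\cH^{g+1}\gg1$ for large $k$.

\subsection{Almost Primitivity}

\begin{prop}\label{Primitive}
We have $\|\bar\cZ\|_*\ll\sqrt\varepsilon$ for all large $k$.
\end{prop}

\begin{proof}
For any $\bar D$ on $\cX_k$, we have
\begin{align}\label{Split}
\bar\cZ\bar D\bar\cH^{g-1}=\bar\cZ\bar D\bar\cH_0^{g-1}+(g-1)\,\cZ D\cH^{g-2}.
\end{align}
We bound the two terms, uniformly in $\bar D$.

First consider the geometric term. Let $\|\cdot\|_\geo$ be the geometric seminorm for $\cH$. Since $a(1)$ is bounded by $\bar\cH$, Lemma \ref{Mixed} gives
$$|D\cH^g|\ll\|\bar D\|,\qquad|D^2\cH^{g-1}|\ll\|\bar D\|^2.$$
Hence $\|D\|_\geo\ll\|\bar D\|$. By (b), the seminorms $\|\cG\|_\geo$, $\|\cP-P\|_\geo$ and $\|\cL-L\|_\geo$ are all $o(1)$.

Replace the factors $\cH$ by $\cH'$ one at a time. Then replace one factor $\cP$ by $P$, and $\cL$ by $L$. At each step, the error is the product of $D$, one of the three small classes above, and classes bounded by $7\cH$. The geometric case of Lemma \ref{Mixed} gives
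$$\cZ D\cH^{g-2}=(2P\cP+L\cT)D\cH'^{g-2}+o(1)\|\bar D\|.$$
In the first term on the right, we may push $D$ down along the alteration by (c). By Lemma \ref{Flat}, this term does not change when $\cP$, $\cT$ or $\cH'$ is modified by a divisor contained in the fibers over $\bar C$. So we may replace these classes by their limits $P,\Theta_\beta,H_0$. The term then vanishes by Lemma \ref{Cycle}(4). Thus
\begin{align}\label{Geo}
\cZ D\cH^{g-2}=o(1)\|\bar D\|.
\end{align}
Taking $\bar D=\bar\cH$, we also get $\cZ\cH^{g-1}=o(1)$.

Now consider the arithmetic term. Put $\bar\cH_\varepsilon=\bar\cH_0+a(\varepsilon)$, and let $\|\cdot\|_\varepsilon$ be its seminorm. For large $k$ we have $\bar\cH_\varepsilon^n\ll\varepsilon$ by Lemma \ref{Cycle}(1), and so $\|\bar\cH_0\|_\varepsilon\ll\sqrt\varepsilon$. Put
$$b=\frac{\bar D\bar\cH_\varepsilon^{n-1}}{\cH^{g+1}},\qquad\bar D'=\bar D-a(b).$$
Since $\bar\cH_\varepsilon$ is bounded by $\bar\cH$, Lemma \ref{Mixed} gives $|b|\ll\|\bar D\|$, and hence $\|\bar D'\|\ll\|\bar D\|$. We have $\bar D'\bar\cH_\varepsilon^{n-1}=0$, so the same lemma gives
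$$\|\bar D'\|_\varepsilon^2=-\bar D'^2\bar\cH_\varepsilon^{n-2}\ll\|\bar D\|^2.$$
By (a), we may also apply Lemma \ref{Mixed} with the polarization $\bar\cH_\varepsilon$. It yields
$$|\bar\cZ\bar D'\bar\cH_0^{g-1}|\ll\|\bar\cH_0\|_\varepsilon\|\bar D'\|_\varepsilon\ll\sqrt\varepsilon\,\|\bar D\|.$$
Finally, $\bar\cZ\,a(b)\bar\cH_0^{g-1}=b\,\cZ\cH^{g-1}=o(1)\|\bar D\|$. Together with (\ref{Split}) and (\ref{Geo}), this proves the proposition.
\end{proof}

Now we finish the proof of Theorem \ref{Inequality}. This is the only place where (H) is used.

\begin{proof}
Let $W=a(f)^2$. By (a) and Lemma \ref{Mixed}, we have $\|W\|_*\ll1$ and $|W^2\bar\cH^{n-4}|\ll1$. Apply (H) to $\alpha=\bar\cZ\pm\sqrt\varepsilon\,W$. By Proposition \ref{Primitive}, for large $k$ we get
$$\bar\cZ^2\bar\cH^{n-4}\pm2\sqrt\varepsilon\,\bar\cZ W\bar\cH^{n-4}\geqslant-c\,\varepsilon,$$
where $c$ depends only on $g$. Let $k\to\infty$. By Lemma \ref{Cycle}(2) and (3), we obtain $|I(f)|\ll\sqrt\varepsilon$. Now let $\varepsilon\to e$ and take the supremum over $f$. This gives $\phi(s)\ll e$.
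\end{proof}

\section{Curves of Small Height and Proof of Theorem \ref{RBC}}\label{Proof3}

\subsection{Reduction to Non-degenerate Sections}\label{Reduction}

Suppose that $X$ is a counterexample to Theorem \ref{RBC}. Let $2r$ be the generic real rank of the Betti map on $X$.

We apply Gao's theorem \cite[Thm.~1.1]{Gao} with $l=r+1$. After a finite covering of the base, it gives an abelian subscheme $B$, of relative dimension $g_B$, with the following property. Let $X'$ be the closure of the image of $X$ under $A\to A/B$, followed by the modular map to the universal abelian variety of dimension $g'=g-g_B$. Then $\dim X'\leqslant r-g_B$.

The Betti rank of $X'$ is at least $2r-2g_B$, so it equals $2\dim X'$. Also $\dim X'\leqslant\dim X-g_B<g'$. The map $A\to A/B$ increases N\'eron--Tate heights by at most a constant factor, so $X'$ has dense small points. The generic point of $X'$ lies in no proper algebraic subgroup of its fiber, because the same is true for $X$. If $X'$ were a point, it would have height zero and be torsion, which is therefore impossible.

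Now use an open subset of $X'$ as the base, with its tautological section. After changing notation, we are in the setting of \S\ref{Invariant} with the following properties.

(i) $1\leqslant d=\dim S<g$, and $s$ is non-degenerate somewhere. So $L^d>0$ by (\ref{Integration}).

(ii) No nonzero endomorphism kills $s$.

(iii) The essential minimum of $\bar L$ is zero. So $\bar L^{d+1}=0$ by the fundamental inequality.

We enlarge the number field $K$ so that all endomorphisms of $A$ over $S_{\bar K}$ are defined over $S$.

\subsection{Curves of Small Height}

\begin{prop}\label{Curves}
Let $\psi$ be smooth and compactly supported in the non-degenerate locus of $S(\C)$, with $0\leqslant\psi\leqslant1$ and $\pm dd^c\psi\leqslant c_1(\bar L)$. There are finite extensions $K_k/K$ and smooth, geometrically integral, closed curves $C_k\subset S_{K_k}$ with $LC_k>0$, such that:

(1) $\End(A|_{C_k})=\End(A/S)$;

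(2) $L_\gamma C_k/LC_k\to L_\gamma L^{d-1}/L^d$ for all $\gamma\in E$;

(3) $\bar L^2C_k/LC_k\to0$;

(4) $\liminf\int\psi\,d\mu_k\geqslant\int\psi\,c_1(\bar L)^d/L^d$, where $\mu_k$ is the measure of \S\ref{DefPhi} on $C_k$.
\end{prop}

\begin{proof}
If $d=1$, take $C_k=S$. Assume that $d\geqslant2$. Choose nef approximations of $\bar L$ on projective models $\mathcal S_k$ with smooth generic fibers. We may assume that $\mathcal S_k$ also carries approximations $\cL_{\gamma,k}$ of $L_\gamma$, for $\gamma$ in a basis of $E$. Thus
$$-\delta_kB_0\leqslant L_\gamma-\cL_{\gamma,k}\leqslant\delta_kB_0,\qquad\delta_k\to0,$$
for a fixed boundary divisor $B_0$. Perturb the $k$-th approximation of $\bar L$ to an arithmetically ample bundle $\bar\cL_k$ with a smooth positive metric. We take the perturbation so small that the finitely many intersection numbers below have the same limits.

By Zhang's theorem \cite{Zha95}, for large divisible $q$ the bundle $q\cL_k$ is very ample, and its sections have a basis $\sigma_1,\ldots,\sigma_R$ of supremum norm at most $1$. Choose $q$ with $(\log R)/q\leqslant1/k$. Consider $d-1$ sections
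$$\sum_{i=1}^R\xi_{ij}\sigma_i,\qquad1\leqslant j\leqslant d-1,$$
where the $\xi_{ij}$ are roots of unity. Such tuples are Zariski dense, so we may take the sections to be general. By Bertini's theorem, they successively cut out smooth geometrically integral subvarieties, ending with a curve $\bar C_k$ which meets $S$. Put $C_k=\bar C_k\cap S_{K_k}$, where $K_k=K(\xi_{ij})$.

By the Lefschetz theorem for general linear sections \cite[II.5.1]{GM}, the map $\pi_1(C_k^{\mathrm{an}})\to\pi_1(S^{\mathrm{an}})$ is surjective. An endomorphism of $A|_{C_k}$ thus gives an endomorphism of one fiber which commutes with the monodromy of $S$. Such an endomorphism extends to $A$ \cite[\S4.4]{Del}. This proves (1).

Put $\Lambda=q^{d-1}[K_k:K]$. We have $\cL_{\gamma,k}\bar C_k=\Lambda\,\cL_{\gamma,k}\cL_k^{d-1}$ and $B_0\bar C_k=\Lambda\,B_0\cL_k^{d-1}=O(\Lambda)$. Hence
\begin{align}\label{Degree}
L_\gamma C_k=\Lambda\big(L_\gamma L^{d-1}+o(1)\big).
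\end{align}
This proves (2), and shows that $LC_k>0$ for large $k$.

Our sections are effective sections of the nef bundle $q\bar\cL_k+a(\log R)$. Cutting by them one at a time, we get, for a fixed nef $\bar M$,
$$\bar M\bar L\,C_k\leqslant\Lambda\,\bar M\bar L\Big(\bar\cL_k+a\big(\tfrac{\log R}{q}\big)\Big)^{d-1}=\Lambda\big(\bar M\bar L^d+o(1)\big).$$
Taking $\bar M=\bar L$ proves (3), since $\bar L^{d+1}=0$. Now take $\bar M=\bar L+a(1-\psi)$, which is nef by Lemma \ref{Glue}. Since $\bar L^2C_k\geqslant0$, we obtain
$$LC_k-\int_{C_k(\C)}\psi\,c_1(\bar L)\leqslant\Lambda\Big(L^d-\int\psi\,c_1(\bar L)^d+o(1)\Big).$$
Together with (\ref{Degree}), this proves (4).
\end{proof}

\subsection{Uniform Positivity of the $\phi$-invariants}

Define $\beta_\infty\in E_\R$ by $\tr(\beta_\infty\gamma)=L_\gamma L^{d-1}/L^d$. As in \S\ref{DefPhi}, it is semipositive.

\begin{lemma}\label{Definite}
The operator $\beta_\infty$ is positive definite.
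\end{lemma}

\begin{proof}
Otherwise, let $\gamma\in E_\R$ be the projector onto its kernel. By (\ref{Integration}), the semipositive form $c_1(\bar L_\gamma)\wedge c_1(\bar L)^{d-1}$ has integral zero. Hence $\gamma\nabla s=0$ on the non-degenerate locus. Fix a complex embedding for which this locus is nonempty. By real analyticity $\gamma\nabla s=0$ on all of $S^{\mathrm{an}}$, and so $\gamma[s]=0$.

The map $\gamma'\mapsto\gamma'[s]$ is linear and defined over $\Q$. So some nonzero endomorphism $\gamma'$ satisfies $[\gamma's]=0$. By Proposition \ref{Manin}, a nonzero multiple of $\gamma's$ is a constant point of a constant abelian subscheme. Its height is at most a constant times $\hat h(s(t))$ for every $t$, so it is zero by (iii). The point is therefore torsion, which contradicts (ii).
\end{proof}

Now we can prove Theorem \ref{RBC}.

\begin{proof}
Suppose that there is a counterexample, and make the reduction of \S\ref{Reduction}. Let $b>0$ be the least eigenvalue of $\beta_\infty$.

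On the non-degenerate locus, the image $V(t)$ of $\nabla s$ has dimension $d<g$ and varies continuously. Fix a general point $t_0$ of this locus. Some nonzero linear form on $\Lie(A_{t_0})$ vanishes on $V(t_0)$, and we approximate it by a multiple of some $m^{1,0}$. In this way we find $m\neq0$ and a small neighborhood $U$ of $t_0$ such that
\begin{align}\label{Small}
\langle F_m(t)u,u\rangle\leqslant\frac b4\,\tr F_m(t)\qquad\text{for all }t\in U\text{ and all unit vectors }u\in V(t).
\end{align}

Let $f$ be the test function (\ref{Test}). Here we choose $\chi\neq0$ so small that $\psi=\chi^2$ satisfies the assumptions of Proposition \ref{Curves}. Let $C_k$ be the curves given by that proposition. The pull-back $f_k$ of $f$ is a test function for $s|_{C_k}$.

Let $\beta_k$ and $\Pi_k$ be the operators of \S\ref{DefPhi} for $C_k$. By parts (1) and (2) of the proposition, $\beta_k\in E$ and $\beta_k\to\beta_\infty$. So $\beta_k\geqslant b/2$ for large $k$. The projector $\Pi_k(t)$ has its image in $V(t)$. By (\ref{Small}),
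$$\tr\big((\beta_k-\Pi_k)F_m\big)\geqslant\frac b4\,\tr F_m\qquad\text{over }U,$$
and likewise over the conjugate of $U$. The function $\tr F_m$ has a positive lower bound on the support of $\chi$. Hence
$$I(f_k)\geqslant c\int\psi\,d\mu_k,$$
with $c>0$ independent of $k$. By part (4), we get $\liminf\phi(s|_{C_k})>0$.

On the other hand, Theorem \ref{Inequality} and part (3) give
$$c(g)\,\phi(s|_{C_k})\leqslant\frac{\bar L^2C_k}{LC_k}\longrightarrow0.$$
This contradiction proves the theorem.
\end{proof}

\end{document}
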